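\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\renewcommand{\theequation}{\thethm}

\newcommand{\SG}{\mathfrak S}
\newcommand{\CM}{\mathbb C}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\NM}{\mathbb N}
\newcommand{\SM}{\mathbb S}
\newcommand{\gG}{\mathfrak g}
\newcommand{\lG}{\mathfrak l}
\newcommand{\pG}{\mathfrak p}
\newcommand{\uG}{\mathfrak u}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ch}{ch}

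\begin{document}

\title[Two-row Kronecker coefficients]{A positive rule for two-row Kronecker
coefficients and multiplication of characters of hyperoctahedral groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\SG_n$ be the symmetric group of degree $n$ and let $\chi_\lambda$ be its
irreducible character indexed by the partition $\lambda$. Products of characters
are governed by the \emph{Kronecker coefficients}
$g(\lambda,\mu,\nu)=\langle\chi_\lambda\chi_\mu\chi_\nu,1\rangle$.
Noncommutative character theory \cite{BS} lifts Young permutation characters to
the Solomon descent algebra and irreducible characters to sums of coplactic
classes, so that scalar products are computed by counting permutations.
Bonnaf\'e and Hohlweg \cite{BH} extended this theory to the hyperoctahedral group
$W_n$. For any partitions $\mu$ and $\nu$ of $n$, their results provide explicit
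subsets $A_k$ of $W_n$ such that
$$g\bigl((n-k,k),\mu,\nu\bigr)=|A_k|-|A_{k-1}|$$
(see \S\ref{coplactic}). However, this formula involves a subtraction. Finding a
rule without subtraction for all Kronecker coefficients is Problem~10 in Stanley's
list \cite{St}. Blasiak \cite{Bl} found one when one of the three partitions is a
hook. When one of them has two rows, the rules known to us need a further
hypothesis: a second partition has two rows \cite{RW,Ro,BMS}, or has a long first
row or column compared with $k$ \cite{BO}, or the other two are the same rectangle
\cite{PPS}.

We give here a rule in which $\mu$ and $\nu$ are arbitrary. If $\kappa$ is a
partition and $j\ge 1$, let $\ell(\kappa)$ be the number of parts of $\kappa$, let
$m_j(\kappa)$ be the number of parts equal to $j$, and let
$Q_j(\kappa)=\sum_i\min(j,\kappa_i)$. A \emph{configuration} for $(\mu,\nu)$ is a
sequence of partitions $(\kappa^b)_{b\in\ZM}$ such that
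$$|\kappa^b|=\mu_{b+1}+\mu_{b+2}+\cdots,\qquad
|\kappa^{-b}|=\nu_{b+1}+\nu_{b+2}+\cdots\qquad(b\ge0),$$
and such that all the integers
$$p_j^b=3j\,\delta_{b,0}+Q_j(\kappa^{b-1})-2Q_j(\kappa^b)+Q_j(\kappa^{b+1})
\qquad(b\in\ZM,\ j\ge1)$$
are non-negative. For $m\ge1$ and $p\ge0$, \emph{trees of type} $(m,p)$ are
defined by induction on $m$.
\begin{itemize}
\item The only tree of type $(1,p)$ is a leaf, of \emph{weight} $p$.
\item Let $m\ge2$. The root of a tree of type $(m,p)$ is labelled by an integer
$e\ge0$ and a partition $\rho\ne(1^m)$ of $m$, such that $p'=p-2(m-1)e$ is at
least $2\ell(\rho)-2$. To the root is attached, for each $j$ with $m_j(\rho)>0$,
one tree of type $\bigl(m_j(\rho),\,j(p'+2)-2Q_j(\rho)\bigr)$.
\end{itemize}
A \emph{forest} for $(\mu,\nu)$ is a configuration together with a tree of type
$(m_j(\kappa^b),p_j^b)$ for each pair $(b,j)$ such that $m_j(\kappa^b)>0$. Then:

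\bigskip

\noindent{\bf Theorem.}
{\it Let $\lambda=(\lambda_1,\lambda_2)$, $\mu$ and $\nu$ be partitions of $n$.
Then $g(\lambda,\mu,\nu)$ is the number of pairs $(F,T)$, where $F$ is a forest
for $(\mu,\nu)$ and $T$ is a semistandard tableau with at most two rows, whose
lengths differ by $\lambda_1-\lambda_2$, and whose content is the list of the
weights of the leaves of $F$. Moreover, these Kronecker coefficients form a
function in the class $\#\mathrm P$, even when the parts of the partitions are
written in binary.}

\bigskip

This theorem is proved in \S\ref{type A}. Equivalently, it is a branching rule
from $\GL_{2m}$ to $\GL_m\times\GL_2$. By transposition it also covers partitions
$\lambda$ with two columns.

The theorem is the type $A$ case of a statement on Dynkin diagrams (Theorem
\ref{main}). Type $D$ gives a rule for the Schur expansions of the plethysms
$s_\lambda[e_2]$ and $s_\lambda[h_2]$, where $\lambda$ has two rows (Theorem
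\ref{plethysm}). In Section \ref{hyper} we deduce two positive rules for the
irreducible characters of $W_n$ indexed by a pair of partitions with at most two
rows each. The first decomposes the product of such a character with any
irreducible character. The second gives its multiplicity in the restriction of
any irreducible character of $\SG_{2n}$. The last section contains some
computations in $\SG_6$.

The proof has two steps, and each has a precursor. We first write a multiplicity
space for $\SL_2$ as a sum of tensor products of modules $\Sym^m(\Sym^p\CM^2)$
(Proposition \ref{fermionic}). In type $A$, the corresponding $q$-identity is due
to Kirillov \cite{Ki1,Ki2}. He obtained it from parabolic Kostka polynomials, and
used it to prove that principal specializations of Kronecker products are
unimodal. We derive it in all simply laced types from the theorem of Ardonne,
Di~Francesco and Kedem on fusion products \cite{AK,DK}. We then decompose
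$\Sym^m(\Sym^p\CM^2)$ by iterating the identity of O'Hara and Zeilberger
\cite{OH,Ze}. The idea of recording this iteration by trees belongs to Pak, Panova
and Swanson \cite{PPS}, and our trees are a compressed form of theirs. They also
treat plethysm coefficients, but those in which the two-row partition indexes the
constituent, not the outer function. To our knowledge, the rule for arbitrary
$\mu$ and $\nu$, the bound on its binary size, the rule in type $D$ and the
applications to $W_n$ are new.

\bigskip

\noindent{\it Remark.}
We do not solve the general Kronecker problem. The method computes multiplicities
for a group $\SL_2$ acting irreducibly on $\CM^r$. For $r=2$ these determine the
multiplicities for $\GL_r$, but for $r\ge3$ they only give certain positive linear
combinations of Kronecker coefficients.

\section{Configurations and forests}

We write $\SM_\lambda$ for the Schur functor attached to $\lambda$,
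$\lambda'$ for the transpose of $\lambda$, and $c^\nu_{\alpha\beta}$ for the
Littlewood--Richardson coefficients. All vector spaces are complex.

\subsection{Representations of $\SL_2$}
Let $V_p=\Sym^p\CM^2$. If $M$ is a finite-dimensional $\SL_2$-module, we denote by
$\ch M$ the trace of $\mathrm{diag}(q^{1/2},q^{-1/2})$ on $M$. It determines $M$ up
to isomorphism. We have $\ch V_p=q^{-p/2}(1+q+\dots+q^p)$, and therefore
\begin{equation}\label{gauss}
\ch\Sym^mV_p=q^{-mp/2}\qbin{m+p}{m}.
\end{equation}
A \emph{$k$-tableau} is a semistandard tableau with at most two rows, the first
being longer than the second by exactly $k$ boxes. By Pieri's rule for $\GL_2$,
\begin{equation}\label{pieri}
[V_{w_1}\otimes\dots\otimes V_{w_l}:V_k]
=\bigl|\{k\text{-tableaux of content }(w_1,\dots,w_l)\}\bigr|.
\end{equation}
This number does not depend on the order of the $w_i$.

\subsection{Configurations}
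Let $\Gamma$ be a connected simply laced Dynkin diagram, with vertex set $I$ and
Cartan matrix $(C_{bc})$. We fix a vertex $0\in I$, an integer $N\ge2$ and a family
$d=(d_b)\in\NM^I$. For a family of partitions $\kappa=(\kappa^b)_{b\in I}$ with
$|\kappa^b|=d_b$, we set $m_j^b=m_j(\kappa^b)$ and
$$p_j^b=Nj\,\delta_{b,0}-\sum_{c\in I}C_{bc}\,Q_j(\kappa^c),\qquad
c(\kappa)=\frac12\sum_{b,c\in I}C_{bc}\sum_{i,i'}\min(\kappa^b_i,\kappa^c_{i'}).$$
We call $\kappa$ a \emph{configuration} for $(\Gamma,d,N)$ if $p_j^b\ge0$ for all
$b\in I$ and $j\ge1$. Since $\sum_jj\,m_j^0=d_0$ and
$\sum_jm_j^b\,Q_j(\kappa^c)=\sum_{i,i'}\min(\kappa^b_i,\kappa^c_{i'})$, we have
\begin{equation}\label{area}
\sum_{b,j}m_j^b\,p_j^b=Nd_0-2c(\kappa).
\end{equation}
We shall study the $\SL_2$-module
$$M(\Gamma,d,N)=\bigoplus_\kappa\ \bigotimes_{b,j}\Sym^{m_j^b}V_{p_j^b},$$
where $\kappa$ runs over the configurations.

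\begin{exa}\label{A1}
Take $\Gamma$ of type $A_1$, $d_0=m$ and $N=p+2$. Since
$Q_j(\rho)\le j\,\ell(\rho)$, with equality for $j=1$, a partition $\rho$ of $m$ is
a configuration if and only if $p\ge2\ell(\rho)-2$. In that case the integers
$p_j=j(p+2)-2Q_j(\rho)$ are non-negative. This shows that the definition of trees
in the introduction makes sense. Moreover $c(\rho)\ge m$, so
$\sum_jm_j(\rho)\,p_j\le mp$ by (\ref{area}).
\end{exa}

\subsection{Forests}
A \emph{forest} for $(\Gamma,d,N)$ is a configuration together with a tree of type
$(m_j^b,p_j^b)$ for each $(b,j)$ such that $m_j^b>0$. Its \emph{weight} is the list
of the weights of its leaves. To fix the order of this list, we number the
vertices of $\Gamma$, order the pairs $(b,j)$ lexicographically, and order the
subtrees at each vertex by increasing $j$. We denote by $\mathcal F(\Gamma,d;k)$
the set of pairs $(F,T)$, where $F$ is a forest for $(\Gamma,d,3)$ and $T$ is a
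$k$-tableau whose content is the weight of $F$.

\begin{prop}\label{size}
Assume that $\Gamma$ is of type $A$ or $D$ and has $R$ vertices. Let $B\ge2$ be an
upper bound for $k$ and the $d_b$. Then the elements of $\mathcal F(\Gamma,d;k)$
can be encoded injectively by binary words of length polynomial in $R$ and
$\log B$, and the words so obtained can be recognized in polynomial time.
\end{prop}

\begin{proof}
We encode a configuration by the lists of its parts. The inequalities $p_1^b\ge0$
read $\sum_cC_{bc}\,\ell(\kappa^c)\le3\delta_{b,0}$. In types $A$ and $D$, the
entries of the inverse Cartan matrix lie between $0$ and $R$. Hence
$$\ell(\kappa^b)\le3R\qquad\text{for all }b\in I.$$
As a function of the real variable $j\ge0$, the expression $p_j^b$ vanishes at $0$
and is piecewise linear. Its slope changes only at the parts of the $\kappa^c$, and
its final slope is non-negative. So it is enough to test the inequalities
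$p_j^b\ge0$ at these parts.

A forest thus has at most $3R^2$ trees. Their types $(m,p)$ satisfy $m\le3R$ and
$p\le6B$, because $j\le B$ and a vertex of $\Gamma$ has at most three neighbours.
If $\rho\ne(1^m)$, then $\sum_jm_j(\rho)\le m-1$. By induction, a tree of type
$(m,p)$ therefore has at most $m$ leaves and at most $m-1$ other vertices. By
Example \ref{A1}, the product $mp$ does not increase when we pass to a subtree. So
all the integers occurring in the trees are at most $18RB$.

Finally, a tableau with at most two rows and content $(w_1,\dots,w_l)$ is encoded
by the numbers $y_i$ of entries $i$ in its second row. It is a $k$-tableau if and
only if
$$0\le y_i\le w_i,\qquad \sum_{h\le i}y_h\le\sum_{h<i}(w_h-y_h)\quad(1\le i\le l),
\qquad\sum_i(w_i-2y_i)=k.$$
All these conditions are checked in polynomial time.
\end{proof}

\section{Symmetric algebras of abelian nilradicals}

\subsection{Notation}
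Let $\gG$ be the simple Lie algebra with diagram $\Gamma$. Let
$(\alpha_b)_{b\in I}$ be its simple roots, $(f_b)_{b\in I}$ its negative Chevalley
generators, and $\varpi$ the fundamental weight attached to the vertex $0$. From
now on, we assume that \emph{the coefficient of $\alpha_0$ in the highest root is
$1$}. Then
$$\gG=\uG^-\oplus\lG\oplus\uG^+,$$
where $\lG$ is the Levi subalgebra attached to $I\setminus\{0\}$ and the
subalgebras $\uG^\pm$ are abelian. Let $\pG=\lG\oplus\uG^+$. We denote by
$L(\Lambda)$ and $E(\Lambda)$ the simple modules of highest weight $\Lambda$ for
$\gG$ and $\lG$ respectively. The module $E(s\varpi)$ has dimension one, and for
every dominant weight $\Lambda$ we have
\begin{equation}\label{coinv}
L(\Lambda)/\uG^-L(\Lambda)\simeq E(\Lambda).
\end{equation}
We set
$$n=d_0\qquad\text{and}\qquad\gamma=\sum_{b\in I}d_b\alpha_b,$$
and we assume that $-\gamma$ is dominant for $\lG$.

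\subsection{Fusion products}
We recall a construction of Feigin and Loktev \cite{FL}. Let $s\ge1$ and let
$z_1,\dots,z_N$ be distinct complex numbers. The current algebra
$\gG[t]=\gG\otimes\CM[t]$ acts on $\mathcal T=L(s\varpi)^{\otimes N}$: the element
$x\otimes f$ acts by $\sum_if(z_i)\,x^{(i)}$, where $x^{(i)}$ is the action of $x$
on the $i$-th factor. Let $v\in\mathcal T$ be the tensor product of the highest
weight vectors. The enveloping algebra $U(\gG[t])$ is graded by the degree in $t$,
and we set
$$\mathcal T_{\le k}=U(\gG[t])_{\le k}\,v,\qquad
\mathcal G_k=\mathcal T_{\le k}/\mathcal T_{\le k-1}.$$
The graded $\gG$-module $\mathcal G=\bigoplus_k\mathcal G_k$ is the \emph{fusion
product} of $N$ copies of $L(s\varpi)$.

Because of our assumption on $\alpha_0$, the evaluation module $L(s\varpi)$ is a
Kirillov--Reshetikhin module of $\gG[t]$. The graded multiplicities in fusion
products of such modules are known. Ardonne and Kedem \cite{AK} bounded them above
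by the fermionic sums of \cite{HKOTY}, and the work of Di~Francesco and Kedem
\cite{DK} shows that the bound is an equality (see also \cite{Na}). We need the
following case.

\begin{thm}[Ardonne--Kedem, Di Francesco--Kedem]\label{AKDK}
Assume that $\Lambda=Ns\varpi-\gamma$ is dominant. Then
$$\sum_{k\ge0}[\mathcal G_k:L(\Lambda)]\,q^k
=\sum_\kappa q^{c(\kappa)}\prod_{b,j}\qbin{m_j^b+\tilde p_j^{\,b}}{m_j^b},$$
where
$\tilde p_j^{\,b}=N\min(j,s)\,\delta_{b,0}-\sum_cC_{bc}\,Q_j(\kappa^c)$, and where
$\kappa$ runs over the families of partitions such that $|\kappa^b|=d_b$ and
$\tilde p_j^{\,b}\ge0$ for all $b$ and $j$.
\end{thm}

In the notation of \cite{HKOTY}, the right-hand side is $M(W,\Lambda,q^{-1})$.
When $s$ is large, the left-hand side can be computed directly.

\begin{lem}\label{stable}
Assume that $s\ge n$ and that $\Lambda=Ns\varpi-\gamma$ is dominant. Then
$[\mathcal G_k:L(\Lambda)]$ is the multiplicity of $E(-\gamma)$ in the component
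of degree $k$ in $t$ of
$$\Sym^n\bigl(\uG^-\otimes(\CM t\oplus\CM t^2\oplus\dots\oplus\CM t^{N-1})\bigr).$$
\end{lem}

\begin{proof}
In a module with highest weight $\Lambda_0$, we call \emph{depth} of a weight
$\Lambda_0-\sum_bn_b\alpha_b$ the integer $n_0$. The algebra $\lG$ preserves the
depth and $\uG^-$ increases it by one.

The module $L(s\varpi)$ is the quotient of the Verma module with highest weight
vector $v_s$ by the submodule generated by the $f_bv_s$ ($b\ne0$) and by
$f_0^{s+1}v_s$. The quotient by the first family is $\Sym(\uG^-)\otimes E(s\varpi)$.
The last vector is singular and has depth $s+1$, so it generates a submodule
concentrated in depths $>s$. Therefore the map
$$\Sym(\uG^-)\longrightarrow L(s\varpi),\qquad a\longmapsto av_s,\leqno(*)$$
is surjective, and bijective in depths $\le s$.

Let $P\subset\CM[t]$ be the space of polynomials of degree $<N$. Since $\uG^-[t]$
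is abelian, there is a map
$$\varphi:\Sym(\uG^-\otimes P)\otimes E(Ns\varpi)\longrightarrow\mathcal T,
\qquad a\otimes1\longmapsto av.$$
It commutes with $\lG$, and with $\uG^-=\uG^-\otimes1$, which acts on the source by
multiplication. Evaluation at $z_1,\dots,z_N$ identifies $P$ with $\CM^N$, and
identifies $\varphi$ with the $N$-th tensor power of $(*)$. So $\varphi$ is
surjective, and bijective in depths $\le s$.

We now compare the filtrations. The line $\CM v$ is stable under $\pG[t]$. By the
Poincar\'e--Birkhoff--Witt theorem, $\mathcal T_{\le k}=\Sym(\uG^-[t])_{\le k}\,v$.
The action of $x\otimes f$ is unchanged if $f$ is replaced by its remainder modulo
$\prod_i(t-z_i)$, and this operation does not increase the degree. So
$\mathcal T_{\le k}$ is the image under $\varphi$ of the elements of degree $\le k$
in $t$.

It follows that, in depths $\le s$, the graded space $\mathcal G$ is isomorphic to
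the source of $\varphi$, compatibly with the actions of $\lG$ and $\uG^-$. As
$n\le s$, the component of depth $n$ of $\mathcal G/\uG^-\mathcal G$ is
$$\Sym^n\bigl(\uG^-\otimes(P/\CM1)\bigr)\otimes E(Ns\varpi).$$
By (\ref{coinv}), $[\mathcal G_k:L(\Lambda)]$ is the multiplicity of
$E(\Lambda)=E(-\gamma)\otimes E(Ns\varpi)$ in $\mathcal G_k/\uG^-\mathcal G_k$.
Since $\Lambda$ has depth $n$, the lemma follows.
\end{proof}

\begin{prop}\label{fermionic}
For every $N\ge2$, there is an isomorphism of $\SL_2$-modules
$$\Hom_\lG\bigl(E(-\gamma),\Sym^n(\uG^-\otimes V_{N-2})\bigr)\simeq M(\Gamma,d,N).$$
\end{prop}

\begin{proof}
Let $H$ be the left-hand side. Choose $s\ge1$ such that $s\ge d_b$ for all $b$, and
let $\Lambda=Ns\varpi-\gamma$. This weight is dominant, because $-\gamma$ is
dominant for $\lG$ and $\langle\Lambda,\alpha_0^\vee\rangle\ge Ns-2n\ge0$. We have
$q+q^2+\dots+q^{N-1}=q^{N/2}\ch V_{N-2}$. So, by Lemma \ref{stable}, the left-hand
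side of Theorem \ref{AKDK} is $q^{Nn/2}\ch H$.

We have $\tilde p_j^{\,b}=p_j^b$ for $j\le s$. For $j>s$ we have $m_j^b=0$ and
$Q_j(\kappa^c)=d_c=Q_s(\kappa^c)$, so $\tilde p_j^{\,b}=p_s^b$ and $p_j^b\ge p_s^b$.
Hence the sum in Theorem \ref{AKDK} runs exactly over the configurations for
$(\Gamma,d,N)$, and we may replace $\tilde p$ by $p$ in it. By (\ref{gauss}) and
(\ref{area}), the term indexed by $\kappa$ is
$$q^{c(\kappa)+\frac12\sum m_j^bp_j^b}\prod_{b,j}\ch\Sym^{m_j^b}V_{p_j^b}
=q^{Nn/2}\prod_{b,j}\ch\Sym^{m_j^b}V_{p_j^b}.$$
The power of $q$ is the same for all $\kappa$. Therefore $\ch H=\ch M(\Gamma,d,N)$.
\end{proof}

\subsection{Main result}
It remains to decompose the tensor factors of $M(\Gamma,d,N)$.

\begin{lem}\label{trees}
If $m\ge1$ and $p\ge0$, then
$$\Sym^mV_p\simeq\bigoplus_\theta\ \bigotimes_{x}V_{w(x)},$$
where $\theta$ runs over the trees of type $(m,p)$, $x$ runs over the leaves of
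$\theta$, and $w(x)$ is the weight of $x$.
\end{lem}

\begin{proof}
We argue by induction on $m$, the case $m=1$ being clear. Let $m\ge2$. We apply
Proposition \ref{fermionic} to $\gG=\mathfrak{sl}_2$, with $d_0=m$ and $N=p+2$.
Here $\uG^-$ has dimension one, so Example \ref{A1} gives
$$\Sym^mV_p\simeq\bigoplus_{\substack{|\rho|=m\\ 2\ell(\rho)-2\le p}}\
\bigotimes_j\Sym^{m_j(\rho)}V_{j(p+2)-2Q_j(\rho)}.$$
This is the identity of O'Hara and Zeilberger. The partition $(1^m)$ occurs if and
only if $p\ge2(m-1)$, and then it contributes $\Sym^mV_{p-2(m-1)}$. We apply the
identity again to this summand, and continue as long as possible. We obtain
$$\Sym^mV_p\simeq\bigoplus_{(e,\rho)}\
\bigotimes_j\Sym^{m_j(\rho)}V_{j(p'+2)-2Q_j(\rho)},\qquad p'=p-2(m-1)e,$$
where $(e,\rho)$ runs over the possible labels of the root of a tree of type
$(m,p)$. As $\rho\ne(1^m)$, each $m_j(\rho)$ is smaller than $m$, and the induction
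hypothesis applies to each factor.
\end{proof}

\begin{thm}\label{main}
Let $\lambda=(\lambda_1,\lambda_2)$ be a partition of $n$. Then
$$[\SM_\lambda(\uG^-):E(-\gamma)]=|\mathcal F(\Gamma,d;\lambda_1-\lambda_2)|.$$
\end{thm}

\begin{proof}
By Cauchy's formula,
$$\Sym^n(\uG^-\otimes V_1)\simeq
\bigoplus_{\lambda=(\lambda_1,\lambda_2)}\SM_\lambda(\uG^-)\otimes V_{\lambda_1-\lambda_2}.$$
A partition of $n$ with at most two rows is determined by $\lambda_1-\lambda_2$.
So, by Proposition \ref{fermionic} with $N=3$, the multiplicity we seek is that of
$V_{\lambda_1-\lambda_2}$ in $M(\Gamma,d,3)$. By Lemma \ref{trees}, this module is
the direct sum over all forests of the modules
$V_{w_1}\otimes\dots\otimes V_{w_l}$, where $(w_1,\dots,w_l)$ is the weight of the
forest. We conclude by (\ref{pieri}).
\end{proof}

\section{Kronecker and plethysm coefficients}

\subsection{Type $A$}\label{type A}
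We now prove the theorem of the introduction. Let $n\ge1$, $r=\ell(\mu)$ and
$r'=\ell(\nu)$. Take $\gG=\mathfrak{sl}(U\oplus U')$, where $\dim U=r$ and
$\dim U'=r'$. We number its simple roots by
$$\alpha_b=\varepsilon_{r-b}-\varepsilon_{r-b+1}\qquad(-r'<b<r).$$
Then $\lG$ consists of the block diagonal matrices and $\uG^-=U^*\otimes U'$. By
Schur--Weyl duality,
$$\SM_\lambda(U^*\otimes U')\simeq\bigoplus_{\alpha,\beta}
\bigl(\SM_\alpha U^*\otimes\SM_\beta U'\bigr)^{\oplus g(\lambda,\alpha,\beta)},$$
where $\alpha$ and $\beta$ run over the partitions of $n$ with at most $r$ and $r'$
parts respectively. The modules $\SM_\alpha U^*\otimes\SM_\beta U'$ are simple and
pairwise non-isomorphic for $\lG$. The highest weight of
$\SM_\mu U^*\otimes\SM_\nu U'$ is $-\gamma$, where
$$\gamma=(\mu_r,\dots,\mu_1,-\nu_1,\dots,-\nu_{r'}).$$
The coefficient $d_b$ of $\alpha_b$ in $\gamma$ is the sum of the first $r-b$
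coordinates. Thus, for $b\ge0$,
$$d_b=\mu_{b+1}+\mu_{b+2}+\cdots\qquad\text{and}\qquad
d_{-b}=\nu_{b+1}+\nu_{b+2}+\cdots.$$
For an integer $b$ which is not a vertex of $\Gamma$, the partition $\kappa^b$ of
the introduction is empty, and the inequalities $p_j^b\ge0$ hold automatically. So
the forests for $(\mu,\nu)$ are exactly the forests for $(\Gamma,d,3)$, and Theorem
\ref{main} gives
\begin{equation}\label{kronecker}
g(\lambda,\mu,\nu)=|\mathcal F(\Gamma,d;\lambda_1-\lambda_2)|.
\end{equation}
The diagram $\Gamma$ has $\ell(\mu)+\ell(\nu)-1$ vertices, and $d_b\le n$ for all
$b$. So the last assertion of the theorem follows from Proposition \ref{size}.
\qed

\begin{rem}
In particular, deciding whether a two-row Kronecker coefficient is non-zero is a
problem in $\mathrm{NP}$. B\"urgisser and Ikenmeyer \cite{BI} proved that computing
Kronecker coefficients is $\#\mathrm P$-hard, by a reduction in which one partition
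has two rows. The two-row problem is therefore $\#\mathrm P$-complete for Turing
reductions.
\end{rem}

\subsection{Type $D$}
If $|\lambda|=n$ and $|\beta|=2n$, let $a(\lambda,\beta)$ be the coefficient of
$s_\beta$ in $s_\lambda[e_2]$. It is the multiplicity of $\SM_\beta U$ in
$\SM_\lambda(\Lambda^2U)$, whenever $\dim U\ge\ell(\beta)$. It vanishes if
$\beta_1>n$, since the weights of $(\Lambda^2U)^{\otimes n}$ have all their
coordinates at most $n$. By \cite[I.8, Example 1]{Ma}, the coefficient of
$s_\beta$ in $s_\lambda[h_2]$ is $a(\lambda,\beta')$.

Let $r=\max(4,\ell(\beta))$ and let $\Gamma$ be the diagram of type $D_r$ with
vertices $0,1,\dots,r-1$. Its edges join $0$ to $2$, and $b$ to $b+1$ for
$1\le b\le r-2$.

\begin{thm}\label{plethysm}
Let $\lambda=(\lambda_1,\lambda_2)$ be a partition of $n$ and let $\beta$ be a
partition of $2n$ with $\beta_1\le n$. Set
$$d_0=n,\qquad d_1=n-\beta_1,\qquad d_b=\beta_{b+1}+\beta_{b+2}+\cdots\quad(b\ge2).$$
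Then $a(\lambda,\beta)=|\mathcal F(\Gamma,d;\lambda_1-\lambda_2)|$. In particular,
these coefficients form a function in $\#\mathrm P$, the parts being written in
binary.
\end{thm}

\begin{proof}
Take $\gG=\mathfrak{so}_{2r}$, with simple roots
$\alpha_0=\varepsilon_{r-1}+\varepsilon_r$ and
$\alpha_b=\varepsilon_{r-b}-\varepsilon_{r-b+1}$ for $1\le b\le r-1$. The
coefficient of $\alpha_0$ in the highest root is $1$. We have
$\lG=\mathfrak{gl}(U)$ and $\uG^-=\Lambda^2U^*$, where $\dim U=r$. The highest
weight of $\SM_\beta U^*$ is $-\gamma$, where
$\gamma=\sum_i\beta_i\varepsilon_{r+1-i}$. The relations
$$d_0-d_1=\beta_1,\qquad d_0+d_1-d_2=\beta_2,\qquad
d_b-d_{b+1}=\beta_{b+1}\quad(b\ge2)$$
show that $\gamma=\sum_bd_b\alpha_b$. It remains to apply Theorem \ref{main} and
Proposition \ref{size}.
\end{proof}

\section{Hyperoctahedral groups}\label{hyper}

We view $W_n$ as the group of permutations $w$ of $\{\pm1,\dots,\pm n\}$ such that
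$w(-i)=-w(i)$, and we denote by $\ell_t(w)$ the number of $i>0$ such that $w(i)<0$.
Its irreducible characters $\chi_{(\alpha,\beta)}$ are indexed by pairs of
partitions of total size $n$, as in Specht's construction \cite[I, Appendix B]{Ma}.
We shall use them in the following form. Let $A=A^+\oplus A^-$ be a
$\ZM/2\ZM$-graded space. The group $W_n$ acts on $A^{\otimes n}$: the subgroup
$\SG_n$ permutes the factors, and the sign change $(i,-i)$ acts by $\pm1$ on the
subspace $A^\pm$ of the $i$-th factor. Then
\begin{equation}\label{specht}
A^{\otimes n}\simeq\bigoplus_{(\alpha,\beta)}
\SM_\alpha A^+\otimes\SM_\beta A^-\otimes X_{(\alpha,\beta)},
\end{equation}
where $X_{(\alpha,\beta)}$ affords $\chi_{(\alpha,\beta)}$.

\subsection{Coplactic classes}\label{coplactic}
Let $Y$ and $Y'$ be standard tableaux of shapes $\mu$ and $\nu$. Let
$Z_Y\subset\SG_n$ be the set of permutations with recording tableau $Y$, and let
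$X$ be the set of $w\in W_n$ such that $w(1)<\dots<w(n)$. We set
$$A_k=\{w\in XZ_Y\cap(XZ_{Y'})^{-1}\mid\ell_t(w)=k\}.$$

\begin{cor}\label{difference}
If $0\le k\le n/2$, then $|A_k|-|A_{k-1}|=g((n-k,k),\mu,\nu)$. Hence this
difference is the number of pairs $(F,T)$, where $F$ is a forest for $(\mu,\nu)$
and $T$ is an $(n-2k)$-tableau whose content is the weight of $F$.
\end{cor}

\begin{proof}
Bonnaf\'e and Hohlweg \cite[\S\S4.3--4.4]{BH} construct a linear map $\tilde\theta$
from the span of the sums of coplactic classes of $W_n$ onto $\ZM\Irr W_n$, with the
following properties. The coefficient of $1$ in a product $xy$ is
$\langle\tilde\theta(x),\tilde\theta(y)\rangle$. The sum of a coplactic class is
sent to a character $\chi_{(\alpha,\beta)}$, where $|\beta|$ is the value of
$\ell_t$ on the class. The set $XZ_Y$ is a union of coplactic classes, and its sum
is sent to
$\Ind_{\SG_n}^{W_n}\chi_\mu=\sum c^\mu_{\alpha\beta}\,\chi_{(\alpha,\beta)}$.
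Since $\ell_t(w)=\ell_t(w^{-1})$, it follows that
$$|A_k|=\sum_{|\alpha|=n-k,\ |\beta|=k}c^\mu_{\alpha\beta}\,c^\nu_{\alpha\beta}
=\bigl\langle\Ind_{\SG_{n-k}\times\SG_k}^{\SG_n}1,\ \chi_\mu\chi_\nu\bigr\rangle.$$
Now $\chi_{(n-k,k)}$ is the difference of the permutation characters of indices $k$
and $k-1$. The second assertion is (\ref{kronecker}).
\end{proof}

\subsection{Products and restrictions}

\begin{thm}\label{wreath}
Let $\lambda=(\lambda^+,\lambda^-)$ be a pair of partitions of total size $n$, each
having at most two rows.
\begin{itemize}
\item[(a)] If $\mu=(\mu^+,\mu^-)$ and $\nu=(\nu^+,\nu^-)$ are arbitrary pairs of
total size $n$, then the multiplicity of $\chi_\nu$ in $\chi_\lambda\chi_\mu$ is
$$\sum c^{\lambda^+}_{\alpha_1\alpha_2}\,c^{\lambda^-}_{\alpha_3\alpha_4}\,
c^{\mu^+}_{\beta_1\beta_3}\,c^{\mu^-}_{\beta_2\beta_4}\,
c^{\nu^+}_{\gamma_1\gamma_4}\,c^{\nu^-}_{\gamma_2\gamma_3}
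\prod_{i=1}^4g(\alpha_i,\beta_i,\gamma_i),$$
where the sum runs over the partitions such that $|\alpha_i|=|\beta_i|=|\gamma_i|$
and $\ell(\alpha_i)\le2$ for all $i$.
\item[(b)] If $\nu$ is an arbitrary partition of $2n$, then the multiplicity of
$\chi_\lambda$ in $\Res^{\SG_{2n}}_{W_n}\chi_\nu$ is
$$\sum_{\alpha,\beta}c^\nu_{\alpha\beta}\,a(\lambda^+,\alpha')\,a(\lambda^-,\beta).$$
\end{itemize}
Every factor in these sums is given by the Littlewood--Richardson rule, by
{\rm(\ref{kronecker})} or by Theorem \ref{plethysm}. So both multiplicities are
numbers of tuples of forests and tableaux.
\end{thm}

\begin{proof}
(a) The characters of $W_n$ are real, so the multiplicity is
$\langle\chi_\lambda\chi_\mu\chi_\nu,1\rangle$. Let $A$, $B$ and $C$ be graded
spaces whose components have dimension at least $n$. By (\ref{specht}), this number
is the multiplicity of
$$\SM_{\lambda^+}A^+\otimes\SM_{\lambda^-}A^-\otimes\SM_{\mu^+}B^+\otimes
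\SM_{\mu^-}B^-\otimes\SM_{\nu^+}C^+\otimes\SM_{\nu^-}C^-$$
in the space of $W_n$-invariants of $(A\otimes B\otimes C)^{\otimes n}$. This space
is the $n$-th symmetric power of
\begin{multline*}
(A^+\otimes B^+\otimes C^+)\oplus(A^+\otimes B^-\otimes C^-)\\
\oplus(A^-\otimes B^+\otimes C^-)\oplus(A^-\otimes B^-\otimes C^+).
\end{multline*}
The symmetric algebra of the $i$-th summand contains the tensor product of the
Schur functors $\SM_{\alpha_i}$, $\SM_{\beta_i}$, $\SM_{\gamma_i}$ of its three
factors with multiplicity $g(\alpha_i,\beta_i,\gamma_i)$. We multiply these four
decompositions by the Littlewood--Richardson rule. In a non-zero term, each
$\alpha_i$ is contained in $\lambda^+$ or $\lambda^-$, so it has at most two rows.

\medskip

(b) Let $\dim U\ge2n$. We apply (\ref{specht}) to $A=U\otimes U$, with
$A^+=\Sym^2U$ and $A^-=\Lambda^2U$. The action of $W_n$ on
$A^{\otimes n}=U^{\otimes2n}$ is the restriction of that of $\SG_{2n}$. By
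Schur--Weyl duality, the multiplicity we seek is that of $\SM_\nu U$ in
$\SM_{\lambda^+}(\Sym^2U)\otimes\SM_{\lambda^-}(\Lambda^2U)$. This is the stated sum.
\end{proof}

\section{The case of $\SG_6$}

We first take $\mu=\nu=(3,2,1)$. Then $|\kappa^0|=6$, $|\kappa^{\pm1}|=3$ and
$\kappa^{\pm2}=(1)$. The inequalities $p_1^{\pm2}\ge0$ force $\kappa^{\pm1}$ to have
at least two parts. If one of them had three parts, then $p_1^{\pm1}\ge0$ would
give $\ell(\kappa^0)\ge5$, contradicting $p_1^0\ge0$. So $\kappa^{\pm1}=(2,1)$, and
then $\ell(\kappa^0)=3$. The inequality $p_2^1\ge0$ excludes $\kappa^0=(4,1,1)$.
There remain two configurations, and each carries exactly one forest. Table~I gives
the non-zero weights of their leaves and the number of $k$-tableaux with this
content.

\begin{center}
\begin{tabular}{|c|c||c|c|c|c|}
\hline
$\kappa^0$ & non-zero weights & $k=6$ & $k=4$ & $k=2$ & $k=0$\\
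\hline\hline
$(3,2,1)$ & $p_1^0=1,\ p_2^0=2,\ p_3^0=3$ & 1 & 2 & 2 & 1\\
$(2,2,2)$ & $p_2^{-1}=1,\ p_2^{1}=1$ & 0 & 0 & 1 & 1\\
\hline
\multicolumn{2}{|c||}{total} & 1 & 2 & 3 & 2\\
\hline
\end{tabular}

\medskip
{\bf Table I. The square of $\chi_{(3,2,1)}$}
\end{center}

\medskip

\noindent So $\chi_{(6)}$, $\chi_{(5,1)}$, $\chi_{(4,2)}$ and $\chi_{(3,3)}$ occur in
$\chi_{(3,2,1)}^2$ with multiplicities $1$, $2$, $3$ and $2$.

For $\mu=\nu=(3,3)$, the only configuration is $\kappa^0=(3,3)$,
$\kappa^{\pm1}=(3)$. It has $p_3^0=3$ and $p_3^{\pm1}=0$. There are two trees of
type $(2,3)$, with $e=0$ and $e=1$, and their leaves have weights $6$ and $2$. So
the two-row constituents of $\chi_{(3,3)}^2$ are $\chi_{(6)}$ and $\chi_{(4,2)}$,
each with multiplicity one.

Finally, we restrict $\chi_{(2,2,1,1)}$ to $W_3$. In Theorem \ref{plethysm} we have
$d=(3,1,2,1)$, and the only configuration is
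$$\kappa^0=(2,1),\qquad\kappa^1=\kappa^3=(1),\qquad\kappa^2=(1,1).$$
It carries one forest, whose non-zero weights are $p_1^0=1$ and $p_2^0=2$. There is
one $3$-tableau and one $1$-tableau of content $(1,2)$. So
$\chi_{(\emptyset,(3))}$ and $\chi_{(\emptyset,(2,1))}$ each occur once in this
restriction.

\begin{thebibliography}{HKOTY}

\bibitem[AK]{AK} E.~Ardonne and R.~Kedem, Fusion products of Kirillov--Reshetikhin
modules and fermionic multiplicity formulas, \emph{J. Algebra} {\bf 308} (2007),
270--294.

\bibitem[BO]{BO} C.~Ballantine and R.~Orellana, A combinatorial interpretation for
the coefficients in the Kronecker product $s_{(n-p,p)}*s_\lambda$,
\emph{S\'em. Lothar. Combin.} {\bf 54A} (2006).

\bibitem[Bl]{Bl} J.~Blasiak, Kronecker coefficients for one hook shape,
\emph{S\'em. Lothar. Combin.} {\bf 77} (2017).

\bibitem[BMS]{BMS} J.~Blasiak, K.~Mulmuley and M.~Sohoni, Geometric complexity
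theory IV: nonstandard quantum group for the Kronecker problem,
\emph{Mem. Amer. Math. Soc.} {\bf 235} (2015).

\bibitem[BS]{BS} D.~Blessenohl and M.~Schocker, \emph{Noncommutative character
theory of the symmetric group}, Imperial College Press, 2005.

\bibitem[BH]{BH} C.~Bonnaf\'e and C.~Hohlweg, Generalized descent algebra and
construction of irreducible characters of hyperoctahedral groups (with an appendix
by P.~Baumann and C.~Hohlweg), \emph{Ann. Inst. Fourier} {\bf 56} (2006), 131--181;
arXiv:math/0409199.

\bibitem[BI]{BI} P.~B\"urgisser and C.~Ikenmeyer, The complexity of computing
Kronecker coefficients, Proceedings of FPSAC 2008, 357--368.

\bibitem[DK]{DK} P.~Di Francesco and R.~Kedem, Proof of the combinatorial
Kirillov--Reshetikhin conjecture, \emph{Int. Math. Res. Not.} (2008), rnn006.

\bibitem[FL]{FL} B.~Feigin and S.~Loktev, On generalized Kostka polynomials and the
quantum Verlinde rule, \emph{Amer. Math. Soc. Transl. Ser. 2} {\bf 194} (1999),
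61--79.

\bibitem[HKOTY]{HKOTY} G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi and Y.~Yamada,
Remarks on fermionic formula, \emph{Contemp. Math.} {\bf 248} (1999), 243--291.

\bibitem[Ki1]{Ki1} A.~N.~Kirillov, An invitation to the generalized saturation
conjecture, \emph{Publ. Res. Inst. Math. Sci.} {\bf 40} (2004), 1147--1239.

\bibitem[Ki2]{Ki2} A.~N.~Kirillov, Rigged configurations and Catalan, stretched
parabolic Kostka numbers and polynomials: polynomiality, unimodality and
log-concavity, preprint, 2015.

\bibitem[Ma]{Ma} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials},
2nd edition, Oxford University Press, 1995.

\bibitem[Na]{Na} K.~Naoi, Fusion products of Kirillov--Reshetikhin modules and the
$X=M$ conjecture, \emph{Adv. Math.} {\bf 231} (2012), 1546--1571.

\bibitem[OH]{OH} K.~M.~O'Hara, Unimodality of Gaussian coefficients: a constructive
proof, \emph{J. Combin. Theory Ser. A} {\bf 53} (1990), 29--52.

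\bibitem[PPS]{PPS} I.~Pak, G.~Panova and J.~P.~Swanson, A combinatorial
interpretation for certain plethysm and Kronecker coefficients, preprint, 2025.

\bibitem[RW]{RW} J.~B.~Remmel and T.~Whitehead, On the Kronecker product of Schur
functions of two row shapes, \emph{Bull. Belg. Math. Soc. Simon Stevin} {\bf 1}
(1994), 649--683.

\bibitem[Ro]{Ro} M.~H.~Rosas, The Kronecker product of Schur functions indexed by
two-row shapes or hook shapes, \emph{J. Algebraic Combin.} {\bf 14} (2001),
153--173.

\bibitem[St]{St} R.~P.~Stanley, Positivity problems and conjectures in algebraic
combinatorics, in \emph{Mathematics: frontiers and perspectives}, Amer. Math. Soc.,
2000, 295--319.

\bibitem[Ze]{Ze} D.~Zeilberger, Kathy O'Hara's constructive proof of the
unimodality of the Gaussian polynomials, \emph{Amer. Math. Monthly} {\bf 96}
(1989), 590--602.

\end{thebibliography}

\end{document}
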